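# Occurrences of all patterns of length $k$ in a permutation of length $O(k^2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate, uniformly in $\tau\in S_k$, the number of permutations of length $n$ with few occurrences of $\tau$ when $n$ is of order $k^2$. We prove that almost every permutation of length $10^6k^2$ contains all $k!$ patterns of length $k$. This establishes the order of magnitude predicted by a conjecture of Alon, and removes the factor $\log\log k$ from the bound of He and Kwan. In the opposite direction, each pattern of length $k$ occurs in only an exponentially small fraction of the permutations of length at most $0.205k^2$.

2020 Mathematics Subject Classification: Primary 05A05, 60C05; Secondary 05A16, 05D40

## 1. Introduction

For $\pi\in S_n$ and $\tau\in S_k$, a set of $k$ positions at which the entries of $\pi$ have the same relative order as those of $\tau$ is called an *occurrence* of the *pattern* $\tau$ in $\pi$. We write $\psi_r^\tau(n)$ for the number of permutations in $S_n$ with exactly $r$ occurrences of $\tau$. The permutations with $r=0$ *avoid* $\tau$, and the others *contain* it.

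Exact results on $\psi_r^\tau(n)$ concern mostly short patterns. For $\tau=132$, Bóna [B] proved $P$-recursiveness in $n$, and Mansour and Vainshtein [MV] gave a finite procedure that computes the generating function for each $r$. For arbitrary long patterns one looks for estimates, and the first question is at which length $n$ permutations with few occurrences become rare. The Marcus–Tardos theorem [MT] gives $\psi_0^\tau(n)\le L^n$ with $L=L(\tau)$. However, $L$ is superpolynomial in $k$ for almost all $\tau$ (Fox [F]), so this says nothing when $n$ is polynomial in $k$.

The mean number of occurrences is $\binom nk/k!$, which tends to zero for $n\le(e^{-2}-\varepsilon)k^2$. The monotone pattern appears in a random permutation at $n\sim k^2/4$ [LS, VK]. Alon conjectured (see Arratia [A]) that a random permutation of length $(1/4+\varepsilon)k^2$ contains *all* patterns of length $k$ with probability tending to $1$. A simple union bound shows that length $O(k^2\log k)$ suffices. He and Kwan [HK] lowered this to $2000k^2\log\log k$, and proved that length $20k^2$ suffices for almost all patterns. To our knowledge, it has remained open whether length $O(k^2)$ suffices for all patterns simultaneously, although specially constructed permutations of length $(k^2+k)/2$ contain them all (Miller [M]).

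In this note we prove that length $O(k^2)$ does suffice. More precisely, for every $A>1$ there is a constant $C$ such that, for $k$ large,
$$
\psi_0^\tau(n)\le n!\,e^{-k(\log k)^A}\qquad\text{for all }\tau\in S_k\text{ and }n\ge Ck^2 .
$$
Up to a factor of $2$, the same bound holds for the number of permutations with at most $\frac12(n/Ck^2)^k$ occurrences. Our constant is large, and we do not obtain the value $1/4$. We also raise the lower constant $e^{-2}=0.135\ldots$ to $0.205$ for every pattern.

We take from [HK] the passage to a random matrix, and the idea of searching it greedily several times. The difficulty is that different searches may be delayed by the same zeros. He and Kwan deal with it by splitting $\tau$ into a structured and a quasirandom part. We make no use of the structure of $\tau$. Instead, we stretch the pattern vertically at a bounded number of randomly chosen scales, so that each search has to inspect many new entries.

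## 2. Preliminary results

We write $[n]=\{1,\dots,n\}$, and logarithms are natural unless a base is shown. Fix a real $A>1$ and an integer $h>A$, and let $s$ be the least power of $2$ with $s\ge32h$. Throughout Sections 2 and 3, $k$ is sufficiently large in terms of $A$ and $h$. Let $T$ be the power of $2$ with $4(\log k)^A\le T<8(\log k)^A$; thus $T\ge s\ge64$. Put
$$
N=8k,\qquad R=(3s)^hk,\qquad Q=T^{18},
$$
and let $m$ be the largest integer with $Q^{m+1}\le k$. Then $m$ is of order $\log k/\log\log k$.

A *cell* is a pair $(x,y)$, where the *column* $x$ belongs to $[N]$ and the *row* $y$ is a positive integer. A set of cells is *thin* if it has at most $T$ cells in each column.

A *word* is a sequence $w=(w_1,\dots,w_k)$ of distinct positive integers; in particular, every $\tau\in S_k$ is a word. A *schedule* is a function $i:[N]\to[k]$ that satisfies $i(x+1)-i(x)\in\{0,1\}$ and takes no value more than $T$ times. Each schedule determines a *route* of $w$, namely the set of cells $(x,w_{i(x)})$, $x\in[N]$. For example, if $w=(2,7,4,\dots)$ and the schedule begins $1,1,2,3,3$, then the route begins $(1,2),(2,2),(3,7),(4,4),(5,4)$. A route has one cell in each column and at most $T$ cells in each row.

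Denote by $H(w,Z)$ the largest number of cells of $Z$ on a route of $w$. For a strictly increasing map $\rho$ of the positive integers into themselves, put
$$
\rho w=(\rho(w_1),\dots,\rho(w_k)),\qquad \rho^{-1}Z=\{(x,v):(x,\rho(v))\in Z\}.
$$
It follows from the definitions that
$$
H(w,Z)\le|Z|,\qquad H(w,Z\cup Z')\le H(w,Z)+H(w,Z'),\qquad H(\rho w,Z)=H(w,\rho^{-1}Z).\tag1
$$
Moreover, $|\rho^{-1}Z|\le|Z|$, and $\rho^{-1}Z$ is thin whenever $Z$ is. Our aim is to find, for a given thin $Z$, a map $\rho$ of bounded expansion for which $H(\rho\tau,Z)$ is small.

An *$\ell$-block* is a set of rows of the form $\{aQ^\ell+1,\dots,(a+1)Q^\ell\}$ with $a\ge0$ an integer. Each $(\ell+1)$-block is a union of $Q$ consecutive $\ell$-blocks. We say that $Z$ is *$\ell$-separated* if any two cells of $Z$ that lie in the same column and the same $(\ell+1)$-block lie in the same $\ell$-block. A thin set is nearly separated for most $\ell$, by the usual doubling argument.

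**Lemma 1.** *For every thin set $Z$ there are partitions $Z=Z_\ell^*\cup Z_\ell'$, $\ell\in[m]$, such that $Z_\ell^*$ is $\ell$-separated and*
$$
\sum_{\ell=1}^m|Z_\ell'|\le|Z|\log_2T .
$$

*Proof.* For each column and each $(\ell+1)$-block, select the $\ell$-block inside it that contains the most cells of $Z$ in this column, taking the lowest one in case of a tie. Put these cells into $Z_\ell^*$, and the remaining cells of $Z$ into $Z_\ell'$.

Fix a cell of $Z$, and let $\nu_\ell$ be the number of cells of $Z$ in its column and its $\ell$-block. Then $1\le\nu_1\le\dots\le\nu_{m+1}\le T$. If the cell belongs to $Z_\ell'$, then $\nu_{\ell+1}\ge2\nu_\ell$. This happens for at most $\log_2T$ values of $\ell$. ∎

We now define a random map adapted to $\ell$-separated sets. Let $\ell\in[m]$ and $J=Q^\ell$. Starting from the bottom, group the $\ell$-blocks into *bands* of $s$ consecutive $\ell$-blocks, so that each $(\ell+1)$-block consists of $Q/s$ bands. In each band:

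- choose one $\ell$-block uniformly at random, and call it *open*;
- choose $U$ uniformly from $\{J/2+1,\dots,J\}$, and *keep* the lowest $U$ rows of the open block.

All these choices are independent. Let $\rho(v)$ be the $v$th kept row. We call $\rho$ a *random stretching of level $\ell$*. Each band has $sJ$ rows, of which more than $J/2$ are kept, and $J\le k$. Hence
$$
\rho(v)\le sJ\lceil 2v/J\rceil\le3sv\qquad\text{for }v\ge k.\tag2
$$

**Lemma 2.** *A sum of $b\ge1$ independent copies of $U$ takes any given value with probability at most $4/(J\sqrt b)$.*

*Proof.* Write the $j$th copy as $J/2+\varepsilon_jJ/4+V_j$, where $\varepsilon_j$ is uniform on $\{0,1\}$, $V_j$ is uniform on $[J/4]$, and all these variables are independent. Condition on $V_2,\dots,V_b$. The value of the sum then determines both $V_1$ and $\varepsilon_1+\dots+\varepsilon_b$. Its probability is therefore at most $(4/J)\binom b{\lfloor b/2\rfloor}2^{-b}\le4/(J\sqrt b)$. ∎

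The next lemma is the heart of the proof. The route in it may be chosen with full knowledge of the stretching.

**Lemma 3.** *Let $\ell\in[m]$, let $Z$ be thin and $\ell$-separated, and let $\rho$ be a random stretching of level $\ell$. Then for every word $w$,*
$$
\mathbb E\,H(\rho w,Z)\le 8N/s .
$$

*Proof.* Put $W=T^4J$. Since $W\le Q^{m+1}\le N/8$, we can divide the columns into at most $9N/(8W)$ *windows*, each consisting of at most $W$ consecutive columns. It suffices to prove the bound $7W/s$ for a set $Z$ contained in one window, and then to add these bounds by (1). So assume that $Z$ lies in one window; in particular, $|Z|\le TW$.

We first bound the number of cells of $Z$ that a route can collect in a single $(\ell+1)$-block. For an $\ell$-block $\beta$, let $n_\beta$ be the number of columns in which $Z$ has a cell in $\beta$. For an $(\ell+1)$-block $\Delta$, put
$$
n_\Delta=\sum_{\beta\subset\Delta}n_\beta,\qquad 
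Y_\Delta=\sum_{\beta\subset\Delta,\ \beta\text{ open}}\min(n_\beta,TJ).
$$
We have $n_\Delta\le W$ because $Z$ is $\ell$-separated, and $\sum_\Delta n_\Delta\le|Z|\le TW$. A route of $\rho w$ meets only open $\ell$-blocks, and it has at most $\min(n_\beta,TJ)$ cells of $Z$ in $\beta$. Thus it has at most $Y_\Delta$ cells of $Z$ in $\Delta$.

Each $\ell$-block is open with probability $1/s$, so $\mathbb EY_\Delta\le n_\Delta/s\le W/s$. The variable $Y_\Delta$ is a sum of independent terms, one for each band, with values in $[0,TJ]$. Hence $\operatorname{Var}Y_\Delta\le TJ\,\mathbb EY_\Delta\le TJn_\Delta$, and
$$
\sum_\Delta\operatorname{Var}Y_\Delta\le T^2JW=W^2/T^2\le W^2/s^2 .
$$
Therefore $Y=\max_\Delta Y_\Delta$ satisfies
$$
\mathbb EY\le\frac Ws+\mathbb E\Big(\sum_\Delta(Y_\Delta-\mathbb EY_\Delta)^2\Big)^{1/2}\le\frac{2W}s.\tag3
$$

Next we show that a route can seldom collect cells from blocks that are far apart. Call two cells *distant* if their $(\ell+1)$-blocks are neither equal nor adjacent. Call an ordered pair of distant cells of $Z$ *linked* if their rows are $\rho(w_i)$ and $\rho(w_j)$ for some $i,j$ with $|i-j|<W$. Let $F$ be the number of linked pairs.

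Consider two distant cells of $Z$, with rows $y<y'$. A whole $(\ell+1)$-block lies strictly between these rows, and it consists of $b=Q/s\ge T^{17}$ bands. Condition on all random choices except the numbers $U$ in these $b$ bands. This determines whether $y$ and $y'$ are kept, and, if $y$ is kept, it determines $\rho^{-1}(y)$.

The pair can be linked only if both rows are kept and $\rho^{-1}(y)=w_i$ for some $i$. This $i$ is unique, since the letters of $w$ are distinct. Then $\rho^{-1}(y')$ has to be one of the fewer than $2W$ letters $w_j$ with $|i-j|<W$. But $\rho^{-1}(y')$ is a constant plus a sum of $b$ independent copies of $U$. By Lemma 2, the pair is linked with probability at most
$$
2W\cdot\frac4{J\sqrt b}\le 8T^{-9/2}\le T^{-4}.
$$
There are at most $(TW)^2$ ordered pairs of cells of $Z$. Hence $\mathbb EF\le W^2/T^2$, and
$$
\mathbb E\sqrt F\le W/s.\tag4
$$

Finally, take any route of $\rho w$, and suppose that it contains $t$ cells of $Z$. Each of them is distant from at least $t-3Y$ of the others. Any two distant cells among them form a linked pair, because a schedule changes by less than $W$ within a window. Thus $t(t-3Y)\le F$, and so $t\le3Y+\sqrt F$. The right hand side does not depend on the route. By (3) and (4), its expectation is at most $7W/s$. ∎

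Composing $h$ stretchings, we obtain the following deterministic statement.

**Theorem 1.** *For every $\tau\in S_k$ and every thin set $Z$, there is a strictly increasing map $\rho:[k]\to[R]$ such that $H(\rho\tau,Z)\le N/2$.*

*Proof.* Take independent pairs $(\ell_1,\rho_1),\dots,(\ell_h,\rho_h)$, where $\ell_j$ is uniform on $[m]$ and $\rho_j$ is a random stretching of level $\ell_j$. Put $\rho=\rho_1\circ\dots\circ\rho_h$. By (2), $\rho(k)\le(3s)^hk=R$.

Define words by $w^{(h)}=\tau$ and $w^{(j-1)}=\rho_jw^{(j)}$, so that $w^{(0)}=\rho\tau$. Using the partitions of Lemma 1, define thin sets by
$$
Z^{(0)}=Z,\qquad Z^{(j)}=\rho_j^{-1}\big((Z^{(j-1)})'_{\ell_j}\big).
$$
By (1),
$$
H(w^{(j-1)},Z^{(j-1)})\le H\big(\rho_jw^{(j)},(Z^{(j-1)})^*_{\ell_j}\big)+H(w^{(j)},Z^{(j)}).\tag5
$$
The set $Z^{(j-1)}$ depends only on the pairs with index less than $j$, and the word $w^{(j)}$ only on those with index greater than $j$. Condition on all these pairs and on $\ell_j$. Lemma 3 then shows that the first term on the right of (5) has expectation at most $8N/s$.

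Since $\ell_j$ is independent of $Z^{(j-1)}$, Lemma 1 gives
$$
\mathbb E|Z^{(j)}|\le\frac{\log_2T}m\,\mathbb E|Z^{(j-1)}|.
$$
Apply (5) for $j=1,\dots,h$, and use $H(\tau,Z^{(h)})\le|Z^{(h)}|$ and $|Z|\le NT$. We get
$$
\mathbb E\,H(\rho\tau,Z)\le\frac{8hN}s+NT\Big(\frac{\log_2T}m\Big)^h .
$$
The first term is at most $N/4$. The second is $N\cdot O\big((\log k)^{A-h}(\log\log k)^{2h}\big)$, which is $o(N)$ because $h>A$. Hence the expectation is less than $N/2$, and some outcome has the required property. ∎

## 3. Main Theorem and its consequences

We index the entries of a $0$–$1$ matrix with $N$ columns by cells. Such a matrix *contains* $\tau$ if it has ones in cells $(x_1,y_1),\dots,(x_k,y_k)$, where $x_1<\dots<x_k$ and $y_1,\dots,y_k$ have the same relative order as the entries of $\tau$. Otherwise it *avoids* $\tau$. A row is *bad* if it has $T$ consecutive zeros. In a *random matrix*, the entries are independent and uniform on $\{0,1\}$.

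**Lemma 4.** *Let $\tau\in S_k$. The probability that a random matrix with $R$ rows and $N$ columns avoids $\tau$ and has no bad row is at most $e^{-kT/2}$.*

*Proof.* We perform $T$ scans of the matrix, each of which inspects at most one cell in every column. Before a scan, let $Z$ be the set of cells inspected so far. This set is thin. Choose a map $\rho$ for $\tau$ and $Z$ as in Theorem 1, by some fixed rule.

The scan starts with $i(1)=1$. In column $x$ it inspects the cell $(x,\rho(\tau(i(x))))$. It puts $i(x+1)=i(x)+1$ if the entry is $1$, and $i(x+1)=i(x)$ otherwise. It stops after finding $k$ ones, which form an occurrence of $\tau$, or after column $N$.

Suppose that the matrix avoids $\tau$ and has no bad row. Then each scan passes through all $N$ columns and finds fewer than $k$ ones. Its function $i$ takes no value more than $T$ times, so it is a schedule, and the inspected cells form a route of $\rho\tau$. By the choice of $\rho$, at least $N/2=4k$ of these cells have not been inspected before. Altogether, the scans inspect at least $4kT$ distinct cells, and fewer than $kT$ of them hold ones.

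Now let the matrix be random. List the entries in the order in which they are first inspected, and continue the list with independent fair bits. Each new cell is determined by the entries already listed, so the list consists of independent fair bits. On the event in the lemma, its first $4kT$ terms include fewer than $kT$ ones. By Hoeffding's inequality [H], this has probability at most $\exp\big(-2(kT)^2/(4kT)\big)=e^{-kT/2}$. ∎

We can now prove our main result.

**Theorem 2.** *For every $A>1$ there is a constant $C$ such that, for all sufficiently large $k$, all $\tau\in S_k$ and all $n\ge Ck^2$,*
$$
\psi_0^\tau(n)\le n!\,e^{-k(\log k)^A}.
$$
*With $h$ and $s$ as in Section 2, one can take $C=24(3s)^h$.*

*Proof.* Let $M$ be a random matrix with $2R$ rows and $N$ columns. Each row is bad with probability at most $N2^{-T}\le e^{-T/2}$, independently of the other rows. So the probability that there are at least $R$ bad rows is at most $4^Re^{-RT/2}\le4^Re^{-kT/2}$.

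If $M$ avoids $\tau$ and has fewer than $R$ bad rows, then some $R$ of its rows form a matrix that avoids $\tau$ and has no bad row. Applying Lemma 4 to each of the at most $4^R$ choices of rows, we get
$$
\Pr(M\text{ avoids }\tau)\le2\cdot4^Re^{-kT/2}.\tag6
$$

To pass to permutations, take a Poisson point process of intensity $\log2$ in the rectangle $[0,N]\times[0,2R]$. Assign $1$ to each unit square of the integer grid that contains a point, and $0$ to the others. The resulting matrix is distributed as $M$. The points define a permutation, and if this permutation avoids $\tau$, then so does the matrix.

Let $\nu$ be the number of points; given $\nu$, the permutation is uniform on $S_\nu$. For $n\ge Ck^2=3RN$ we have $n\ge2\,\mathbb E\nu$, so $\Pr(\nu\le n)\ge1/2$ by Markov's inequality. The ratio $\psi_0^\tau(n)/n!$ is nonincreasing in $n$, since the first $n$ entries of a uniform permutation of length $n+1$ have a uniform relative order. Therefore
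$$
\Pr(M\text{ avoids }\tau)\ge\frac12\cdot\frac{\psi_0^\tau(n)}{n!}.
$$
Together with (6), this gives $\psi_0^\tau(n)/n!\le4^{R+1}e^{-kT/2}$. It remains to recall that $R=O(k)$ and $T/2\ge2(\log k)^A$. ∎

Take $A=3/2$, $h=2$ and $s=64$, so that $C=884736$. Since $k!\le e^{k\log k}$, summing over all patterns gives the following result.

**Corollary 1.** *Let $n\ge10^6k^2$. As $k\to\infty$, a uniformly random permutation of length $n$ contains every pattern of length $k$ with probability tending to $1$.*

The order $k^2$ cannot be improved, because a permutation containing all patterns of length $k$ must satisfy $\binom nk\ge k!$.

Theorem 2 also bounds $\psi_r^\tau(n)$ for $r>0$.

**Corollary 2.** *Let $A$, $C=24(3s)^h$, $k$, $\tau$ and $n$ be as in Theorem 2, and put $r_0=\frac12(n/Ck^2)^k$. Then*
$$
\sum_{0\le r\le r_0}\psi_r^\tau(n)\le2\,n!\,e^{-k(\log k)^A}.
$$

*Proof.* Put $n_0=Ck^2$. Choose $\pi\in S_n$ uniformly, and independently choose a uniform set of $n_0$ positions. The entries in these positions define a uniform permutation $\pi'\in S_{n_0}$. A given occurrence of $\tau$ in $\pi$ survives in $\pi'$ with probability $\binom{n_0}k/\binom nk\le(n_0/n)^k$. So whenever $\pi$ has at most $r_0$ occurrences, $\pi'$ avoids $\tau$ with conditional probability at least $1/2$. Now apply Theorem 2 to $\pi'$. ∎

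The mean number of occurrences of a pattern is at most $(e^2n/k^2)^k$. Thus, for $n\ge Ck^2$ and $k\to\infty$, almost every permutation contains each of the $k!$ patterns at least $c^k$ times as often as the mean, where $c>0$ is a constant.

## 4. Further results and open questions

We finish with a bound in the other direction, which is also valid for every pattern. For $z>0$, put
$$
g(z)=\int_0^\infty\frac{zt}{1+zt}\,e^{-t}\,dt .
$$
Equivalently, $g(z)=\mathbb E(1-e^{-zXY})$, where $X$ and $Y$ are independent exponential variables with mean $1$.

**Theorem 3.** *For all $k,n\ge1$, all $\tau\in S_k$ and all $z>0$,*
$$
1-\frac{\psi_0^\tau(n)}{n!}\le2e^{2\sqrt{n/z}}\,g(z)^k .
$$

*Proof.* A *layout* consists of a partition of the positions of $\tau$ into intervals and a partition of its values into intervals. Assign a vertical strip to each interval of positions and a horizontal strip to each interval of values. The strips are placed side by side in their natural order, and their widths are independent exponential variables with mean $1$. Take a Poisson process of intensity $z$ in the resulting rectangle. The layout *succeeds* if the points contain an occurrence of $\tau$ with every entry in the two strips assigned to it.

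If all the intervals are singletons, the probability of success is $g(z)^k$. We claim that splitting an interval into two never decreases this probability.

By symmetry, it suffices to split an interval of positions $I$ into a left part $I_1$ and a right part $I_2$. Condition on the widths of all other strips and on the points in the other vertical strips. Let $D$ and $E$ be finite sets of points, with $D$ placed to the left of $E$. Write $\mathcal S(D,E)$ for the statement that there is an occurrence with the entries of $I_1$ in $D$, the entries of $I_2$ in $E$, and all other strip requirements satisfied. Call a point $p$ placed between $D$ and $E$ *critical* for $(D,E)$ if $\mathcal S(D\cup\{p\},E)$ holds but $\mathcal S(D,E)$ fails.

Suppose that the layout succeeds before the splitting. Choose a successful occurrence in which the point $p$ used for the last entry of $I_1$ is as far left as possible. Then $p$ is critical for the pair formed by the points of its vertical strip to its left and to its right. So the probability of success is at most the expected number of points with this property.

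After the splitting, the layout succeeds exactly when the first of the two new strips has a point $p$ that is critical for the following pair: the points of that strip to the left of $p$, and all the points of the second strip. There is at most one such point. So the probability of success equals the expected number of these points.

Let $\Pi_u$ and $\Pi'_v$ be independent Poisson processes of intensity $z$ in vertical strips of widths $u$ and $v$. Let $\varphi(u,v)$ be $z$ times the integral over $y$ of the probability that a point at height $y$ is critical for $(\Pi_u,\Pi_v')$. By the Mecke formula [LP, Theorem 4.1], both expectations equal
$$
\int_0^\infty\!\!\int_0^\infty e^{-u-v}\varphi(u,v)\,du\,dv .
$$
Indeed, in the first case $u$ and $v$ are the distances from $p$ to the sides of its strip, whose width $u+v$ has density $e^{-u-v}$. In the second case, $v$ is the width of the second strip, and the first strip is wider than $u$ with probability $e^{-u}$. This proves the claim.

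It follows that the layout with a single strip in each direction succeeds with probability at most $g(z)^k$. Put $a=\sqrt{n/z}$. With probability $e^{-2a}$, both strips have width at least $a$. The rectangle then includes an $a\times a$ square, in which the number of points is Poisson with mean $n$. This number is at least $n$ with probability at least $1/2$, since $n$ is a median of that distribution. Hence
$$
\tfrac12e^{-2a}\big(1-\psi_0^\tau(n)/n!\big)\le g(z)^k .\qquad∎
$$

The number $1-g(1)=0.59634\ldots$ is the Euler–Gompertz constant. Thus $\log g(1)<-0.907$, while $2\sqrt{0.205}<0.906$, and we obtain the following.

**Corollary 3.** *If $n\le0.205k^2$, then each pattern of length $k$ is contained in at most $2e^{-k/1000}n!$ permutations of length $n$.*

Optimizing over $z$ allows any constant smaller than
$$
\lambda=\sup_{z>0}\ \tfrac14z\big(\log g(z)\big)^2\approx0.2076
$$
in place of $0.205$, with a correspondingly smaller exponential rate. Splitting an interval loses nothing in the proof of Theorem 3 when its two parts do not interact through the rest of the pattern. In a random pattern such interactions are mostly indirect, which suggests a question.

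**Question 1.** *For every $\varepsilon>0$, does a random permutation of length $(\lambda+\varepsilon)k^2$ contain a random pattern of length $k$ with probability tending to $1$?*

We have not optimized the constant in Corollary 1. Our method spends a constant factor on each stretching, so finding the best constant will probably require a different idea. The method also gains only a bounded power of $\log k$ in the exponent of Theorem 2, because only about $\log k/\log\log k$ scales are available.

**Question 2.** *Are there constants $C$ and $\delta>0$ such that $\psi_0^\tau(n)\le n!\,e^{-k^{1+\delta}}$ for all large $k$, all $\tau\in S_k$ and all $n\ge Ck^2$?*

## References

[A] R. Arratia, *On the Stanley–Wilf conjecture for the number of permutations avoiding a given pattern*, Electron. J. Combin. **6** (1999), #N1.

[B] M. Bóna, *The number of permutations with exactly $r$ 132-subsequences is $P$-recursive in the size!*, Adv. Appl. Math. **18** (1997), 510–522.

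[F] J. Fox, *Stanley–Wilf limits are typically exponential*, preprint (2013), arXiv:1310.8378.

[HK] X. He and M. Kwan, *Universality of random permutations*, Bull. London Math. Soc. **52** (2020), 515–529.

[H] W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. **58** (1963), 13–30.

[LP] G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

[LS] B. F. Logan and L. A. Shepp, *A variational problem for random Young tableaux*, Adv. Math. **26** (1977), 206–222.

[MV] T. Mansour and A. Vainshtein, *Counting occurrences of 132 in a permutation*, Adv. Appl. Math. **28** (2002), 185–195.

[MT] A. Marcus and G. Tardos, *Excluded permutation matrices and the Stanley–Wilf conjecture*, J. Combin. Theory Ser. A **107** (2004), 153–160.

[M] A. Miller, *Asymptotic bounds for permutations containing many different patterns*, J. Combin. Theory Ser. A **116** (2009), 92–108.

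[VK] A. M. Vershik and S. V. Kerov, *Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux*, Soviet Math. Dokl. **18** (1977), 527–531.
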